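\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem*{definitionintro}{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bH}{\mathbb H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\ov}{\overline}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
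\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Uniformizing Calabi--Yau VHS of low weight]{Uniformization of Calabi--Yau variations of Hodge structure of low weight, Teichm\"uller space, and Lyapunov exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study variations of Hodge structure (VHS) of Calabi--Yau type, over a base of any dimension, whose Kodaira--Spencer map is an isomorphism and whose Weil--Petersson metric is complete.
For complex variations of weight at most $3$, and real ones of weight $4$, we prove that the pairing of two unit period vectors is at least the hyperbolic cosine of their distance.
This yields a global Torelli theorem, discrete and faithful monodromy, and a formula for the top Lyapunov exponent along every curve.
The inequality fails in the next weight in both cases.

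We verify the hypotheses for a family of Selberg integrals.
As a result, the Teichm\"uller space of genus two embeds equivariantly and quasi-isometrically in a symmetric space, and infinitely many quotients of the genus two mapping class group by powers of Dehn twists are linear.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A period map with injective differential need not be injective on the universal cover.
In the classical situations where it is, such as the ball quotients of Deligne and Mostow \cite{DM,Mos}, the base and the period domain have equal dimension, and completeness of the metric makes the period map a covering.
Outside the Hermitian case the image always has positive codimension and this reasoning is unavailable.

Filip \cite{Fil} found a nonclassical situation in which a local condition still controls the global geometry.
He considers a real VHS on a curve with Hodge numbers $(1,1,1,1,1)$, arising as the reduced exterior square of one with Hodge numbers $(1,1,1,1)$.
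His ``assumption A'' asks that the Kodaira--Spencer map of the top Hodge line be an isomorphism, also at the cusps.
From it he deduces a Torelli theorem, the log-Anosov property of the monodromy, and the formula for Lyapunov exponents conjectured by Eskin, Kontsevich, M\"oller and Zorich \cite{EKMZ}.

We show that the Torelli theorem, the exponential growth of the monodromy and the formula for the exponent persist over a base of any dimension, with arbitrary middle Hodge numbers.
They also hold for complex variations of weight $3$.
All of them follow from a single inequality, and we find the weights at which it first fails.
In higher dimension the hypotheses are met by a familiar space, the moduli space of six points on the sphere, and by infinitely many of its orbifold partial compactifications.

\subsection*{Main results}

Let $X$ be a simply connected complex manifold carrying a polarized complex VHS of weight $w$.
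This consists of a vector space $V$ with a nondegenerate hermitian form $h$ and orthogonal decompositions
\[
V=\cV_0(x)\oplus\dots\oplus\cV_w(x),\qquad \cV_j:=\cV^{w-j,j},
\]
with $(-1)^jh$ positive on $\cV_j$, such that the Hodge filtration is holomorphic and satisfies Griffiths transversality.
For a tangent vector $u$, write $\sigma_j(u)\colon\cV_{j-1}\to\cV_j$ for the second fundamental forms.
The VHS is \emph{real} if $V$ has a conjugation that maps each $\cV_j$ isometrically to $\cV_{w-j}$.

We also fix a group $\Gamma$ acting effectively, holomorphically and properly discontinuously on $X$, and a monodromy representation $\rho\colon\Gamma\to\PU(V,h)$ for which the decomposition is equivariant.

\begin{definitionintro}[Assumption U]
The VHS satisfies \emph{assumption U} if $\cV_0$ is a line bundle, the map $\sigma_1\colon TX\to\Hom(\cV_0,\cV_1)$ is an isomorphism, and the K\"ahler metric $g(u):=\norm{\sigma_1(u)}^2$ is complete.
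\end{definitionintro}

In Calabi--Yau geometry $g$ is called the Weil--Petersson metric.
Its distance function is denoted $\dist$, and $e_x$ always denotes a unit vector in $\cV_0(x)$.

\begin{theoremintro}[Uniformization]\label{thm:A}
Suppose that assumption U holds, and that either $w\le3$, or $w=4$ and the VHS is real.
Then $X$ is contractible and
\begin{equation}\label{eq:main}
|h(e_x,e_y)|\ \ge\ \cosh\dist(x,y)\qquad\text{for all }x,y\in X.
\end{equation}
Furthermore:
\begin{enumerate}
\item The map $x\mapsto\cV_0(x)$ is a closed holomorphic embedding into the domain of positive lines in $\bP(V)$.
\item The Hodge metric gives a quasi-isometric embedding of $X$ into the symmetric space of $\PU(V,h)$.
\item The representation $\rho$ is injective and has discrete image.
\end{enumerate}
\end{theoremintro}

For $w=1$ the space $X$ is a complex ball and \eqref{eq:main} is an equality.

\begin{theoremintro}[Formula for the top Lyapunov exponent]\label{thm:B}
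In the setting of Theorem~\ref{thm:A}, suppose that the lines $\cV_0(x)$ span $V$.
Let $C$ be a hyperbolic Riemann surface of finite area, with curvature $-4$, and let $f\colon C\to\Gamma\backslash X$ be any holomorphic map of orbifolds.
Then the top Lyapunov exponent of $f^*V$ over the geodesic flow of $C$ is
\[
\lambda_1=\frac{2}{|\chi(C)|}\int_Cf^*c_1(\cV_0),
\]
where $c_1(\cV_0)$ is the Chern form of the Hodge metric.
\end{theoremintro}

So the lower bound of \cite{EKMZ} is attained on every curve.
For Filip's rank $5$ variations, with $f$ the identity, this recovers his formula.

\begin{theoremintro}[Failure in the next weight]\label{thm:C}
On the unit disc there are a complex VHS of weight $4$ and a real VHS of weight $5$ that satisfy assumption U, and for which $h(e_x,e_y)=0$ for some $x,y$.
\end{theoremintro}

\subsubsection*{Selberg integrals}
Let $\Mod_{0,n}$ be the mapping class group of the sphere with $n$ unordered marked points, and let $\tau$ be a half twist.
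Call a pair $(n,p)$ \emph{admissible} if
\[
n=6\ \text{ and }\ p\in\{10,14,18,22,\dots\}\cup\{\infty\},\qquad\text{or}\qquad(n,p)=(8,6).
\]
Set $\mu=\frac12-\frac1p$ and $\gamma=\frac14(n\mu-2)$.
The periods of
\[
\omega=\prod_{a<b}(t_a-t_b)^{2\gamma}\ \prod_{a=1}^3\prod_{i=1}^n(t_a-z_i)^{-\mu}\ dt_1\wedge dt_2\wedge dt_3
\]
generate a complex VHS of weight $3$, with monodromy $\rho_{n,p}\colon\Mod_{0,n}\to\PU(V,h)$.
We prove that it satisfies assumption U on a suitable space.
For $p=\infty$ that space is the Teichm\"uller space $\Teich_{0,6}$, which is also the Teichm\"uller space of genus two.

\begin{theoremintro}[Teichm\"uller space inside a symmetric space]\label{thm:D}
Let $\rho=\rho_{6,\infty}$.
\begin{enumerate}
\item The space $\Teich_{0,6}$, with the Teichm\"uller metric, embeds $\rho$-equivariantly and quasi-isometrically in the symmetric space of $\PU(V,h)$.
\item There is $c>1$ such that, for every pseudo-Anosov class $\varphi$ with dilatation $\lambda(\varphi)$, the spectral radius of a lift of $\rho(\varphi)$ to $\mathrm U(V,h)$ lies between $\lambda(\varphi)^{1/c}$ and $\lambda(\varphi)^c$.
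\item For every nonconstant algebraic map $f\colon C\to\cM_{0,6}$ from a smooth curve, with compactification $\ov C$,
\[
\lambda_1=\frac{\deg_{\ov C}f^*K_{\ov{\cM}_{0,6}}(\log\partial)}{|\chi(C)|},
\]
where $\partial$ is the Deligne--Mumford boundary.
\end{enumerate}
\end{theoremintro}

\begin{theoremintro}[Linearity of power quotients]\label{thm:E}
Let $(n,p)$ be admissible with $p<\infty$.
The kernel of $\rho_{n,p}$ is exactly the normal closure $\ncl{\tau^p}$, and the image is discrete.
The group $\Mod_{0,n}/\ncl{\tau^p}$ acts properly discontinuously on a contractible complex manifold of dimension $n-3$.

Consequently, for every $p\ge10$ with $p\equiv2\pmod4$, the genus two mapping class group modulo the $p$-th powers of nonseparating Dehn twists is linear, hence residually finite.
The same holds for the hyperelliptic mapping class group of genus three modulo the sixth powers of its nonseparating Dehn twists.
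\end{theoremintro}

The omitted pair $(6,6)$ has $\gamma=0$, and there the quotient is a Deligne--Mostow lattice in $\PU(3,1)$.
Theorem~\ref{thm:E} continues that example to an infinite family.

\subsection*{Further techniques and results}

\subsubsection*{Spacelike graphs and a maximum principle}
A complete spacelike submanifold of maximal dimension in pseudo-hyperbolic space is a graph.
Lemma~\ref{lem:graph} is a version of this familiar fact for circle bundles with a connection, adapted from the argument used by Collier, Tholozan and Toulisse \cite{CTT}.
It applies directly in real weight $4$.
In weight $3$ the base is too small, and we thicken it by the unit ball of $\Hom(\cV_0,\cV_3)$.
The thickening is spacelike provided that $\sigma_3$ is no larger than $\sigma_1$, which we prove by a maximum principle.

\subsubsection*{Limits of the method}
We do not claim an Anosov property.
For $n\ge7$ points, the natural analogue of $\rho_{6,\infty}$ uses $n-3$ integration variables and has weight $n-3$.
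By Theorem~\ref{thm:C}, assumption U alone cannot give \eqref{eq:main} in general in weight $4$, and we do not know whether these representations are faithful.

\subsubsection*{Outline of the text}
Section~\ref{sec:hodge} proves Theorems~\ref{thm:A}, \ref{thm:B} and \ref{thm:C}.
Section~\ref{sec:selberg} computes the Kodaira--Spencer map, the local monodromy and the asymptotics of the Selberg variations.
Section~\ref{sec:teich} verifies assumption U for them and deduces Theorems~\ref{thm:D} and \ref{thm:E}.

\subsubsection*{Notes and references}
Over curves, other conditions on a Higgs field that force quasi-isometric or Anosov monodromy are given by Bronstein--Davalo--Li \cite{BDL} and Li--Zhang \cite{LZ}.
The second paper also works in complex pseudo-hyperbolic space.

The local systems in Section~\ref{sec:selberg} are specializations of those of Lawrence \cite{Law}.
Hodge structures on closely related quantum representations were studied by Deroin--March\'e \cite{DeMa}, who obtained ball quotients from them, and by Godfard \cite{God}.
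Linearity of the genus two mapping class group itself is due to Bigelow--Budney \cite{BB} and Korkmaz \cite{Kor}.
Their representations use transcendental parameters and do not descend to the power quotients, for which see Funar \cite{Fun}.

\subsubsection*{Conventions}
The notation $\norm{\cdot}_x$ and $\ip{\cdot,\cdot}$ refers to the positive definite Hodge metric at $x$, and $\dagger$ to its adjoint.
Tangent vectors are measured with $g$.
We write $A\asymp B$ if $A/B$ is bounded above and below by positive constants.

\section{Hodge theory and spacelike graphs}\label{sec:hodge}

\paragraph{Outline}
In \S\ref{ssec:max} we bound $\sigma_3$ by $\sigma_1$, and in \S\ref{ssec:graph} we prove the graph lemma.
These give Theorem~\ref{thm:A} in \S\ref{ssec:unif}.
The last two subsections treat Lyapunov exponents and the counterexamples.

\subsection{A maximum principle}\label{ssec:max}

\subsubsection{Setup}
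Assumption U is in force.
The flat connection is $\nabla=D+\sigma+\sigma^\dagger$, where $D$ is the Chern connection of the Hodge bundles.
The field $\sigma=\sum\sigma_j$ is holomorphic and satisfies $\sigma(u)\sigma(v)=\sigma(v)\sigma(u)$.
The curvature of $\cV_j$ is
\begin{equation}\label{eq:curv}
\ip{\Theta(u,\ov u)a,a}=\norm{\sigma_{j+1}(u)a}^2-\norm{\sigma_j(u)^\dagger a}^2.
\end{equation}
Put $A(u,v):=\sigma_2(u)\sigma_1(v)e_x$, a symmetric expression in $u,v$.
Since $TX\cong\cV_0^*\otimes\cV_1$ isometrically, the bisectional curvature of $g$ is
\begin{equation}\label{eq:curvT}
\norm{A(u,v)}^2-|u|^2|v|^2-|\ip{u,v}|^2.
\end{equation}
In particular the Ricci curvature is bounded below.

\subsubsection{Bounded curvature}\label{sssec:bounded}
The metric $g_H(u):=\operatorname{tr}\sigma(u)\sigma(u)^\dagger$ is K\"ahler, and its holomorphic sectional curvature is bounded above by a negative constant \cite{GS,Lu}.
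By the Schwarz lemma of Yau and Royden \cite{Roy80}, a holomorphic map into such a manifold from a complete K\"ahler manifold with Ricci curvature bounded below is Lipschitz.
Hence $g\le g_H\le Cg$.
Thus $\sigma$ is bounded, and so is the curvature tensor of $g$.
A complete manifold of bounded curvature has a smooth proper function $\psi\ge0$ with bounded Hessian \cite{Tam}, and we fix one.

\begin{proposition}[The first map dominates the third]\label{prop:dom}
If $w=3$, then $\norm{\sigma_3(u)a}\le|u|\,\norm a$ for all $u\in TX$ and $a\in\cV_2$.
\end{proposition}

\begin{proof}
Let $m(x)$ be the maximum of $|\ip{\sigma_3(u)a,b}|$ over unit vectors $u\in T_xX$, $a\in\cV_2(x)$ and $b\in\cV_3(x)$.
This function is continuous and bounded, and we may assume it is not identically zero.
For $\varepsilon>0$, let $x$ be a point where $\log m^2-\varepsilon\psi$ attains its maximum.
Choose unit vectors there with $\ip{\sigma_3(u)a,b}=m$.
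Maximality gives $\sigma_3(u)a=mb$ and $\sigma_3(u)^\dagger b=ma$.

Extend $u$, $a$ and $\beta:=\ip{\cdot,b}$ to local holomorphic sections of $TX$, $\cV_2$ and $\cV_3^*$ whose covariant derivatives vanish at $x$.
The smooth function
\[
\log\frac{|\beta(\sigma_3(u)a)|^2}{|u|^2\norm a^2\norm\beta^2}-\varepsilon\psi
\]
has a local maximum at $x$, and the logarithm of the numerator is pluriharmonic.
Take its complex Hessian in the direction $u$.
By \eqref{eq:curv} and \eqref{eq:curvT},
\begin{equation}\label{eq:bochner}
\bigl(\norm{A(u,u)}^2-2\bigr)+\bigl(m^2-\norm{\sigma_2(u)^\dagger a}^2\bigr)+m^2\le C\varepsilon .
\end{equation}
For any unit vector $v$, commutativity of $\sigma$ gives
\[
m\,\ip{A(u,v),a}=\ip{\sigma_3(u)A(u,v),b}=\ip{\sigma_3(v)A(u,u),b}.
\]
The last term has modulus at most $m\norm{A(u,u)}$.
The vectors $\sigma_1(v)e_x$ fill the unit sphere of $\cV_1$, so $\norm{\sigma_2(u)^\dagger a}\le\norm{A(u,u)}$.
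Now \eqref{eq:bochner} gives $m(x)^2\le1+C\varepsilon$.
Therefore $\log m^2\le\log(1+C\varepsilon)+\varepsilon\psi$ on all of $X$.
Let $\varepsilon\to0$.
\end{proof}

\subsection{The graph lemma}\label{ssec:graph}

\subsubsection{Setup}
Let $E$ be a real vector space with a nondegenerate symmetric form $B$ whose maximal negative definite subspaces have dimension $d$.
Let $Y$ be a connected complete Riemannian manifold of the same dimension $d$.
Let $\pi\colon\widehat Y\to Y$ be a circle bundle with a horizontal distribution $H$.
Suppose that $\iota\colon\widehat Y\to E$ is a smooth map with $B(\iota,\iota)=1$ and
\begin{equation}\label{eq:spacelike}
-B(d\iota\,\xi,d\iota\,\xi)\ge|d\pi\,\xi|^2\qquad\text{for all }\xi\in H.
\end{equation}

\begin{lemma}[Graph lemma]\label{lem:graph}
Suppose that $\iota$ maps the fiber over some $o\in Y$ into a positive definite plane $P$.
Then $Y$ is contractible, and the orthogonal projection to $P$ satisfies
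\[
|\pr_P\iota(y)|\ge\cosh\dist_Y(\pi(y),o)\qquad\text{for all }y\in\widehat Y.
\]
\end{lemma}

\begin{proof}
Choose an orthogonal splitting $E=E_+\oplus E_-$ into definite subspaces with $P\subset E_+$.
Use the Euclidean norms $\pm B$ on them and write $\iota=\iota_++\iota_-$.
For $\xi\in H$, condition \eqref{eq:spacelike} reads
\begin{equation}\label{eq:expand}
|d\iota_-\xi|^2\ge|d\iota_+\xi|^2+|d\pi\,\xi|^2 .
\end{equation}
So $d\iota_-\colon H\to E_-$ is injective, hence bijective, and $Z:=\iota_-^{-1}(0)$ is a one-dimensional submanifold.

\emph{Topology.}
Let $\eta$ be the horizontal vector field with $d\iota_-\eta=-\iota_-$.
Along its flow $\iota_-$ is multiplied by $e^{-t}$.
By \eqref{eq:expand}, the forward trajectory of $y$ projects to a curve of length at most $|\iota_-(y)|$.
Since $Y$ is complete, the trajectory stays in a compact set.
Its speed there is $O(e^{-t})$, so it converges to a point of $Z$, locally uniformly in $y$.
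Thus $\widehat Y$ deformation retracts onto $Z$, and $Z$ is connected.
As $Z$ contains the circle $\pi^{-1}(o)$, it equals that circle.
The homotopy sequence of $\pi$ now shows that $Y$ is contractible.

\emph{A first bound.}
Put $F:=|\pr_P\iota|$.
We claim that $F>1$ outside $Z$.
Parametrize a trajectory of $\eta$ by $r\ge0$ so that
\[
\iota_-=(\sinh r)\,c,\qquad\iota_+=(\cosh r)\,a(r),
\]
where $c$ and $a(r)$ are unit vectors, $c$ is constant, and $a(0)\in P$.
Then \eqref{eq:expand} gives $|a'(r)|<1/\cosh r$.
The angle between $a(r)$ and $a(0)$ is therefore less than $\int_0^rds/\cosh s=\arccos(1/\cosh r)$.
Hence $B(\iota,a(0))>1$ for $r>0$, which proves the claim.

\emph{Growth.}
At a point outside $Z$, put $v:=F^{-1}\pr_P\iota$ and $T:=d\iota(H)$.
The space $T$ is maximal negative definite and orthogonal to $\iota$.
So we can write $v=F\iota+v_T+v'$ orthogonally, with $v_T\in T$ and $B(v',v')\ge0$.
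From $B(v,v)=1$ we get
\[
|v_T|^2:=-B(v_T,v_T)\ge F^2-1 .
\]
Let $\xi$ be the horizontal field with $d\iota\,\xi=v_T/|v_T|$.
Then $|d\pi\,\xi|\le1$ and
\[
dF(\xi)=B(d\iota\,\xi,v)=-|v_T|\le-\sqrt{F^2-1}.
\]
So $\operatorname{arcosh}F$ decreases at rate at least $1$ along $\xi$.
By completeness, the trajectory of $y$ can only end by approaching $Z$, and it does so within time $\operatorname{arcosh}F(y)$.
This bounds $\dist_Y(\pi(y),o)$ as required.
\end{proof}

\subsection{Uniformization}\label{ssec:unif}

We now prove Theorem~\ref{thm:A}.
Fix $x\in X$.

\subsubsection{Weight at most three}
Take $E=V$ and $B=\operatorname{Re}h$, and set $\cV_3=0$ if $w<3$.
Let $\widehat Y$ be the bundle of vectors $v=v_0+v_3\in\cV_0\oplus\cV_3$ with $\norm{v_0}^2-\norm{v_3}^2=1$, and let $\iota(v)=v$.
The quotient $Y$ by unit scalars is the open unit ball bundle in $\Hom(\cV_0,\cV_3)$.
Its real dimension is $2\dim_\bC(\cV_1\oplus\cV_3)$, the negative index of $B$.

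Call a path $v(t)$ horizontal if $h(\dot v,v)=0$.
If it lies over a path in $X$ with velocity $u$, then
\[
\dot v=D_tv+\sigma_1(u)v_0+\sigma_3(u)^\dagger v_3 .
\]
The three terms lie in $\cV_0\oplus\cV_3$, $\cV_1$ and $\cV_2$ respectively.
Proposition~\ref{prop:dom} gives
\[
-h(\dot v,\dot v)=|u|^2\norm{v_0}^2-\norm{\sigma_3(u)^\dagger v_3}^2-h(D_tv,D_tv)\ \ge\ |u|^2-h(D_tv,D_tv).
\]
The right side is the Riemannian metric on $Y$ assembled from $g$, the connection $D$, and the complex hyperbolic metric on the fibers.
It is complete, because the base and the fibers are complete and $D$-parallel transport is isometric.

Apply Lemma~\ref{lem:graph} with $P=\cV_0(x)$, at the point $e_y\in\widehat Y$.
The projection $Y\to X$ is a homotopy equivalence and does not increase distances.
So $X$ is contractible and \eqref{eq:main} holds.

\subsubsection{Real weight four}
Take $E=V_\bR$, $B=h$ and $Y=X$.
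The negative index is $\dim_\bC(\cV_1\oplus\cV_3)=\dim_\bR X$.
Let $\widehat Y$ be the unit circle bundle of $\cV_0$ with its Chern connection, and put $\iota(e)=(e+\ov e)/\sqrt2$.
Along a horizontal path we have $\dot e=\sigma_1(u)e$, so \eqref{eq:spacelike} holds with equality.

Apply Lemma~\ref{lem:graph} with $P$ the real part of $\cV_0(x)\oplus\cV_4(x)$.
It shows that $X$ is contractible and that
\[
|h(e_y,e_x)+h(\ov{e_y},e_x)|\ge\cosh\dist(x,y).
\]
Minimizing over the phase of $e_y$, we see that $|h(e_y,e_x)|-|h(\ov{e_y},e_x)|$ has absolute value at least $\cosh\dist(x,y)$.
This difference is continuous in $y$ and equals $1$ at $y=x$, so it is positive.
Inequality \eqref{eq:main} follows.

\subsubsection{The consequences}
The map $x\mapsto\cV_0(x)$ is an immersion by assumption.
It is injective and proper by \eqref{eq:main}, which proves (1).
The quantity
\[
\delta(x,y):=\log\sup_{v\ne0}\frac{\norm v_y}{\norm v_x}
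\]
is comparable to the distance between the two Hodge metrics in the symmetric space.
Since $\norm{e_x}_y\ge|h(e_x,e_y)|$ and $\sigma$ is bounded,
\begin{equation}\label{eq:qi}
\dist(x,y)-\log2\ \le\ \log|h(e_x,e_y)|\ \le\ \delta(x,y)\ \le\ C\dist(x,y).
\end{equation}
This proves (2).
By (1), an element of $\ker\rho$ fixes every point of $X$, so it is trivial.
By (2) and proper discontinuity, only finitely many elements of $\Gamma$ map into a given compact subset of $\PU(V,h)$.
This proves (3). \qed

\subsection{Lyapunov exponents}

In this subsection the lines $\cV_0(x)$ span $V$.

\begin{lemma}[One matrix coefficient controls the norm]\label{lem:coef}
For each compact $Q\subset X$ there is a constant $C_Q$ such that
\[
\delta(x,y)\le\log|h(e_x,e_y)|+C_Q\qquad\text{for all }x,y\in\Gamma Q.
\]
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}\label{eq:hurwitz}
\norm{e_y}_x\le C\,|h(e_x,e_y)|\qquad\text{for }x\in\Gamma Q,\ y\in X.
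\end{equation}
By equivariance we may take $x\in Q$.
If the claim fails, some multiples of vectors $e_{y_k}$ converge to a nonzero $v\in V$ that is orthogonal to $\cV_0(x')$ for some $x'\in Q$.
The holomorphic sections $h(\cdot,e_{y_k})$ of $\cV_0^*$ vanish nowhere, by \eqref{eq:main}.
By Hurwitz's theorem $h(\cdot,v)$ vanishes identically on $\cV_0$.
This contradicts the spanning hypothesis.

Now fix points $x_i$ such that the $e_{x_i}$ form a basis of $V$.
For $x\in Q$ and $y\in\Gamma Q$, two applications of \eqref{eq:hurwitz} give
\[
\norm{e_{x_i}}_y\le C|h(e_y,e_{x_i})|\le C'\norm{e_y}_x\le C''|h(e_x,e_y)|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Lift $f$ to the universal cover $\bH$ of $C$.
Let $z_t$ be the lift of a unit speed geodesic chosen according to the Liouville probability measure, and write $\mathbb E$ for expectation.
Put $\delta_T:=\delta(f(z_0),f(z_T))$, so that $\lambda_1=\lim\mathbb E\,\delta_T/T$ by Kingman's theorem.
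The Ahlfors--Schwarz lemma for $g_H$ gives $\delta_T=O(T)$ uniformly.

Consider $\ell(z):=\log|h(e_{f(z)},e_{f(z_0)})|$.
We have $0\le\ell(z_T)\le\delta_T$.
By Lemma~\ref{lem:coef}, $\delta_T-\ell(z_T)$ is bounded when $z_0$ and $z_T$ lie over a fixed compact subset of $C$.
The probability of this event is as close to $1$ as we like, uniformly in $T$.
Hence $\lambda_1=\lim\mathbb E\,\ell(z_T)/T$.

The pairing never vanishes, so $\ell$ is smooth and its Laplacian comes only from the curvature of $\cV_0$.
Explicitly $\Delta\ell=2\phi$, where $\phi:=f^*g/g_{\mathrm{hyp}}$ is a bounded function on $C$.
Apply Green's formula on the disc of radius $T$ about $z_0$ and average over $z_0\in C$.
Since $\Delta\log\cosh r=2$ in curvature $-4$, we obtain
\[
\mathbb E\,\ell(z_T)=\ov\phi\,\log\cosh T,
\]
where $\ov\phi$ is the mean of $\phi$.
Thus $\lambda_1=\ov\phi$.
Finally, $C$ has hyperbolic area $\frac\pi2|\chi(C)|$, and its $f^*g$-area is $\pi\int_Cf^*c_1(\cV_0)$.
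\end{proof}

\subsection{Failure in the next weight}

\subsubsection{Monomial curves}
Take integers $0=k_0<k_1=1<k_2<\dots<k_w$ and put $c_j:=\prod_{i\ne j}(k_i-k_j)^{-1}$, which has sign $(-1)^j$.
On $V=\bC^{w+1}$ let $h(u,v)=\sum c_ju_j\ov{v_j}$.
For $|z|<1$ let $\Pi(z):=(z^{k_0},\dots,z^{k_w})$.
Then
\[
h(\Pi(z),\Pi(z'))=R(z\ov{z'}),\qquad R(x):=\sum c_jx^{k_j}.
\]
We check that the osculating flags of $\Pi$ define a VHS.

The function $\kappa(s):=R(e^{-s})$ is the lower left entry of $\exp(sL)$, where $L$ has diagonal entries $-k_j$, subdiagonal entries $1$, and zeros elsewhere.
For $|z|^2=e^{-s}$, the Gram determinant of the vectors $(z\partial_z)^a\Pi$ with $0\le a<r$ is $\det(\kappa^{(a+b)}(s))_{0\le a,b<r}$.
This equals $(-1)^{r(r-1)/2}$ times the lower left $r\times r$ minor of $\exp(sL)$.
That minor is positive for $s>0$.
Indeed, $L$ acts on $\Lambda^rV$ with nonnegative off-diagonal entries, and a chain of positive entries joins the first basis vector to the last.

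So the signs of $h$ alternate along the osculating flag.
At $z=0$ the flag extends as the coordinate flag, where they also alternate.
The map $\sigma_1$ is an isomorphism because $k_1=1$.
The metric $g=-\partial\ov\partial\log R(|z|^2)$ is complete because $R$ vanishes at $1$, to order $w$.
Thus assumption U holds.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
For the exponents $(0,1,3,4,5)$ and $(0,1,3,4,6,7)$, the polynomial $R$ is a positive multiple of
\[
(1-x)^4(2+3x)\qquad\text{and}\qquad(1-x)^5(5+11x+5x^2)
\]
respectively.
Both have a root in $(-1,0)$, which gives orthogonal period vectors.

In the second case $k_{5-j}=7-k_j$ and $c_{5-j}=-c_j$.
The form $\sum c_ju_jv_{5-j}$ is symplectic.
Its value on $\Pi(z),\Pi(z')$ is $(z')^7R(z/z')$, which vanishes to order $5$ on the diagonal.
So the osculating flag is self-dual, and the conjugation $(v_j)\mapsto(\ov{v_{5-j}})$ makes the VHS real.
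\end{proof}

\section{Selberg local systems}\label{sec:selberg}

\paragraph{Outline}
In \S\ref{ssec:ks} we show that $\sigma_1$ is an isomorphism on the open moduli space.
In \S\ref{ssec:twist} we bound the order of a half twist.
In \S\ref{ssec:asym} we estimate the Hodge norm of $\omega$ near every boundary point.

\subsection{The Kodaira--Spencer map}\label{ssec:ks}

\subsubsection{Setup}
In this subsection the weights may be unequal.
Fix rational numbers $0<\mu_i<1$ and $0<\gamma\le\frac14$ with $\sum_{i=1}^n\mu_i=2+4\gamma$.
Let $z=(z_1,\dots,z_n)$ be distinct points of $\bC$, and let $U$ be the space of unordered triples of distinct points of $\bP^1\setminus z$.
It is the complement in $\operatorname{Sym}^3\bP^1=\bP^3$ of the discriminant $\{\Delta=0\}$ and of $n$ planes $\{l_i=0\}$.
If $dx$ is the volume form in the elementary symmetric functions of the $t_a$, then
\[
\omega=\prod_{a<b}(t_a-t_b)^{2\gamma}\prod_{a,i}(t_a-z_i)^{-\mu_i}\,dt=\Delta^{\gamma-1/2}\prod_il_i^{-\mu_i}\,dx .
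\]
The condition on $\sum\mu_i$ says that $\omega$ has no zero or pole along $t_a=\infty$.
It also says that a M\"obius transformation of all the variables multiplies $\omega$ by a function of $z$.

View $\omega$ as a form with values in a rank one local system $\cL$ of finite order, and put
\[
I:=\operatorname{image}\bigl(H^3_c(U,\cL)\to H^3(U,\cL)\bigr).
\]
This is an eigenspace in the interior cohomology of a finite cover of $U$.
As $z$ varies it is therefore a polarized complex VHS of weight $3$, with polarization given by the intersection form \cite{Del71}.
It induces a VHS on $\Teich_{0,n}$, equivariant for a projective action of the mapping classes that preserve the weights.

\subsubsection{Logarithmic forms}\label{sssec:log}
Let $Z$ be obtained from $(\bP^1)^3$ by blowing up the points $(z_i,z_i,z_i)$, and then the small diagonal and the lines $t_a=t_b=z_i$.
The preimage of $\bP^3\setminus U$ under $\nu\colon Z\to\bP^3$ has normal crossings.
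Let $\mathcal A^\bullet(\cL)$ be the logarithmic de Rham complex of the Deligne extension.
Its sections are logarithmic forms multiplied by nonnegative powers of the equations of the boundary.
The $S_3$-invariant part of its hypercohomology is $H^*(U,\cL)$.
The filtration by degree induces the Hodge filtration $F$, and its spectral sequence degenerates at $E_1$ \cite{Del71,Tim}.

Let $\cT$ be the sheaf on $\bP^3$ of vector fields tangent to $\bP^3\setminus U$.
It is the $S_3$-invariant direct image of $\bigoplus_a\pr_a^*T_{\bP^1}(-z)$.
It has the local basis $\sum_at_a^j\prod_i(t_a-z_i)\,\partial_{t_a}$ for $j=0,1,2$, with determinant $\Delta\prod l_i$.
Its sections are tangent to all the centers of blow-up, so they lift to logarithmic vector fields on $Z$.
By the K\"unneth formula,
\begin{equation}\label{eq:kunneth}
H^1(\bP^3,\cT)=H^1(\bP^1,T_{\bP^1}(-z))=T_z\cM_{0,n}.
\end{equation}

We will also use the locally defined $\cL^*$-valued form $\omega':=\Delta^{-\gamma-1/2}\prod l_i^{\mu_i-1}dx$.
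Relative to a logarithmic volume form on $Z$, the orders of $\omega$ and $\omega'$ along the boundary divisors are found by scaling:
\[
\begin{array}{l|c|c}
\text{divisor}&\omega&\omega'\\ \hline
j\text{ of the }t_a\text{ collide }(j=2,3)&(j-1)(1+j\gamma)&(j-1)(1-j\gamma)\\
j\text{ of the }t_a\text{ tend to }z_i\ (j=1,2,3)&j(1-\mu_i)+j(j-1)\gamma&j\mu_i-j(j-1)\gamma
\end{array}
\]
All orders of $\omega$ are positive.
So $\omega$ is square integrable and defines a class in $F^3I$, with $\norm\omega^2=\int|\omega|^2$ up to a constant factor.

\begin{proposition}[Local uniformization]\label{prop:ks}
The class of $\omega$ spans $F^3I$, and $\sigma_1$ is injective.
If $\mu_i\ge2\gamma$ for all $i$, then $\sigma_1$ is an isomorphism.
\end{proposition}

\begin{proof}
Contraction with $\omega$ gives an inclusion $\Lambda^k\cT\to(\nu_*\mathcal A^{3-k}(\cL))^{S_3}$.
It is an isomorphism in codimension one.
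The source is locally free and the target is torsion-free, so it is an isomorphism everywhere.
For $k=0$ we obtain $F^3H^3(U,\cL)=\bC\omega$.
For $k=1$, the Leray spectral sequence gives an injection
\[
H^1(\bP^3,\cT)\hookrightarrow H^1(Z,\mathcal A^2(\cL))^{S_3}=\operatorname{Gr}^2_FH^3(U,\cL).
\]
The second fundamental form is cup product with the logarithmic Kodaira--Spencer class \cite{Katz}.
So under \eqref{eq:kunneth} this injection is $u\mapsto\pm\sigma_1(u)\omega$.

It remains to prove that $\dim F^2I\le n-2$ when $\mu_i\ge2\gamma$.
Let $\cK^\bullet$ be the complex of analytic sheaves on $\bP^3$ with
\[
\cK^j=\Delta^{1/2-\gamma}\prod_il_i^{\mu_i}\cdot\Lambda^j\cT^*\ \cong\ \Lambda^j\cT^*\otimes K_{\bP^3}
\]
and with the exterior derivative as differential.
Over $U$ it resolves $\cL^*$, so the natural map from compactly supported to ordinary cohomology factors as
\[
H^3_c(U,\cL^*)\longrightarrow\mathbf H^3(\bP^3,\cK^\bullet)\longrightarrow H^3(U,\cL^*).
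\]
The image $I'$ of the composite is dual to $I$, and $F^2I$ is the annihilator of $F^2I'$.

Sections of $\cK^j$ are contractions of $\omega'$ with sections of $\Lambda^{3-j}\cT$.
When $\mu_i\ge2\gamma$, all orders of $\omega'$ are nonnegative, so these sections pull back to $\mathcal A^j(\cL^*)$.
The second arrow therefore maps the filtration by degree into the Hodge filtration, and its image contains $I'$.
By Serre duality and \eqref{eq:kunneth},
\[
\dim F^2I=\dim I'/F^2I'\le h^3(\cK^0)+h^2(\cK^1)=h^0(\mathcal O)+h^1(\cT)=n-2.\qedhere
\]
\end{proof}

\subsubsection{The variation $V$}
From now on $(n,p)$ is admissible and all $\mu_i$ equal $\mu$.
For $n=6$ we have $\gamma=\frac14-\frac3{2p}$, and for $n=8$ we have $(\mu,\gamma)=(\frac13,\frac16)$.
In all cases $\mu\ge2\gamma$.

By Deligne's semisimplicity theorem \cite{Del87}, $I$ is a direct sum of complex subvariations with irreducible monodromy.
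The line $F^3I$ lies in one summand, which we call $V$.
It is the span of all parallel translates of $\omega$, so it is preserved by $\Mod_{0,n}$.
This defines $\rho_{n,p}$.
By Proposition~\ref{prop:ks}, $\cV_0$ is a line and $\sigma_1$ is an isomorphism for $V$ over $\Teich_{0,n}$.

\subsection{The order of a half twist}\label{ssec:twist}

\subsubsection{Scaling exponents}
If $s$ of the $z_i$ and $j$ of the $t_a$ shrink together by a factor $\varepsilon$, then $\omega$ scales to leading order by $\varepsilon^{\alpha_s(j)}$, where
\[
\alpha_s(j):=j(1-s\mu)+j(j-1)\gamma,\qquad0\le j\le3 .
\]

\begin{proposition}[Finite local monodromy]\label{prop:twist}
If $p<\infty$, then $\tau^p$ acts trivially on $I$.
\end{proposition}

\begin{proof}
The dual of $I$ is the image of twisted homology in the locally finite homology $H_3^{lf}(U)$.
Join $z_1,\dots,z_n$ by a simple path.
The triples lying on the path form a union of open $3$-cells, which we call chambers.
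The rest of $U$ is a union of open cells of higher dimension, so the chambers span $H^{lf}_3(U)$.

Let $\tau$ be the half twist about the first segment $[z_1,z_2]$.
It sends a chamber with $j$ points on that segment to $\zeta_j:=e^{\pi i\alpha_2(j)}$ times itself, plus chambers with more than $j$ points on that segment.
Hence $\prod_{j=0}^3(\tau-\zeta_j)=0$.
Moreover, the image of $\prod_{j=0}^2(\tau-\zeta_j)$ lies in the span of the chamber $c$ with all three points on $[z_1,z_2]$.

Put $\zeta=e^{2\pi i/p}$ and $k=p\gamma$, a positive integer.
Then
\[
(\zeta_0,\zeta_1,\zeta_2,\zeta_3)=(1,\zeta,\zeta^{k+2},\zeta^{3k+3}).
\]
For $n=6$ we have $p=4k+6$.
These are then four distinct $p$-th roots of unity, so $\tau^p=1$.

For $n=8$ they are $1,\zeta,\zeta^3,1$, and it suffices to show that $c$ is not homologous to a compact cycle.
Complex conjugation exchanges $\cL$ and $\cL^*$, so we may check this in the homology that pairs with $\omega'$.
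Here $\mu=2\gamma$, so $\omega'$ has order $0$ along the exceptional divisor over $(z_1,z_1,z_1)$.
In particular the local system extends across the open part $G$ of that divisor.
The boundary map to $H^{lf}_2(G)$ kills compact cycles.
It sends $c$ to the symmetrization of the chamber $0<t_1-z_1<t_2-z_1<t_3-z_1$, taken up to scale.

By the table in \S\ref{sssec:log}, the residue of $\omega'$ on $G$ has positive order along every boundary divisor of $G$.
So it can be integrated over classes in $H_2^{lf}(G)$.
It has constant phase on the chamber above, so its integral there is nonzero.
Thus $c$ has nonzero boundary.
\end{proof}

\subsection{Asymptotics of the Hodge norm}\label{ssec:asym}

\subsubsection{Cusps}
The function $\alpha_s$ is strictly convex.
Let $m(s)$ be its minimum on $\{0,1,2,3\}$.
From $\alpha_s(j+1)-\alpha_s(j)=1-s\mu+2\gamma j$ one finds the minimizing values of $j$:
\[
\begin{array}{l|c|c|c|c|c}
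&s=2&s=3&s=4&s=5&s=6\\ \hline
n=6,\ p=\infty&0,1&1,2&2,3&&\\
n=6,\ p<\infty&0&1,2&3&&\\
n=8,\ p=6&0&0,1&1,2&2,3&3
\end{array}
\]
The table is symmetric under $(s,j)\mapsto(n-s,3-j)$.
Call a node of a stable curve a \emph{cusp} if it cuts off $s$ marked points and $\alpha_s$ has two minimizers.
We use the same word for the corresponding divisor of $\ov\cM_{0,n}$.
If $p=\infty$, every node is a cusp.
If $p<\infty$, the only other nodes are those that cut off exactly two marked points.

Fix a stable curve in $\ov\cM_{0,n}$, with plumbing parameters $q_e$ at its nodes.
Put $\infty$ at a general point of one component; when $p<\infty$, avoid the components cut off by the nodes that are not cusps.
Each node $e$ then corresponds to a shrinking cluster of $s_e$ of the points $z_i$.

\begin{proposition}[Growth of the period vector]\label{prop:asym}
Near this stable curve,
\[
\int|\omega|^2\ \asymp\ \prod_e|q_e|^{2m(s_e)}\prod_{e\ \mathrm{cusp}}\log\frac1{|q_e|}.
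\]
\end{proposition}

\begin{proof}
Cut $\bP^1$ into the following pieces: one piece of bounded geometry for each component, $\log(1/|q_e|)+O(1)$ concentric annuli in each neck, and an infinite sequence of annuli around each $z_i$.
Each annulus has ratio of radii $\exp(1)$.
The pieces are the vertices of a tree, rooted at the piece containing $\infty$.

Place $t_1,t_2,t_3$ in three pieces, not necessarily distinct.
Each $|t_a-z_i|$ is comparable to the scale of the vertex at which the two points separate.
Each $|t_a-t_b|$ is at most a constant times the corresponding scale, and is comparable to it on a definite proportion of the product of the pieces.
In the root piece these distances are measured on the sphere.
Since $\gamma>0$, the integral of $|\omega|^2$ over the product of the pieces is comparable to
\[
\prod_{\text{edges}}\exp(-2\alpha_s(j)),
\]
where $s$ and $j$ count the $z_i$ and the $t_a$ lying beyond the edge.
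We must sum this over all placements.

For the upper bound, the sums along the infinite branches converge because $\alpha_1(j)>0$ for $j\ge1$.
The points placed in a neck divide it into intervals carrying distinct values of $j$.
After we factor out $|q_e|^{2m(s_e)}$, each interval whose value is not a minimizer contributes a factor that decays exponentially in its length.
At most two intervals carry minimizers, and at most one if $e$ is not a cusp.
So the sum over positions in the neck is $O(\log(1/|q_e|))$ for a cusp, and $O(1)$ otherwise.

For the lower bound we need placements that are minimizing on every neck and have one point, in an arbitrary position, in each cusp neck.
If $p=\infty$, put one point in each neck, and $r-3$ points on each component with $r$ special points.
This uses three points.
It leaves $s-2$ of them strictly beyond a neck that cuts off $s$ marked points, as the table requires.

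If $p<\infty$, leave empty the necks that are not cusps and the components they cut off.
The remaining components form a chain, because each end carries at least three marked points and $n<9$.
Arrange $t_1,t_2,t_3$ in this order along the chain.
For $n=6$, put $t_2$ in the cusp neck if there is one.
For $n=8$, put $t_{s-2}$ in the neck with $s$ marked points on its left, whenever that neck is present.
Put the other points on components of the chain, respecting the order.
The table shows that these placements are minimizing.
\end{proof}

\section{Hodge theory and mapping class groups}\label{sec:teich}

\paragraph{Outline}
In \S\ref{ssec:U} we extend the VHS over the divisors that are not cusps, and show that the cusps are at infinite distance.
The applications follow in \S\ref{ssec:appl}.

\subsection{Establishing assumption U}\label{ssec:U}

\subsubsection{Setup}
Remove the cusp divisors from $\ov\cM_{0,n}$.
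If $p<\infty$, give each remaining boundary divisor $\{z_i=z_j\}$ orbifold order $p/2$, so that its local coordinate is $(z_i-z_j)^{2/p}$.
Call the resulting orbifold $\cM_p$.
The quotient $\cM_p/S_n$ is an effective orbifold.
Its fundamental group is
\[
\Gamma_p:=\Mod_{0,n}/\ncl{\tau^p},
\]
with the convention $\Gamma_\infty=\Mod_{0,6}$.
Let $X_p$ be its orbifold universal cover, so that $X_\infty=\Teich_{0,6}$.

By Proposition~\ref{prop:twist}, $\rho_{n,p}$ factors through $\Gamma_p$ and the local monodromy is trivial on the orbifold charts.
A period map extends holomorphically across a normal crossing divisor with trivial monodromy \cite{Sch}.
So $V$ defines a $\Gamma_p$-equivariant VHS on $X_p$.

\begin{proposition}[No branching]\label{prop:nobranch}
The map $\sigma_1$ is an isomorphism on every chart of $\cM_p$, and $X_p$ is a manifold.
\end{proposition}

\begin{proof}
We may assume $p<\infty$.
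The map $\sigma_1$ is holomorphic, between bundles of equal rank, and invertible off the boundary.
Its degeneracy locus is therefore a union of boundary divisors.
By symmetry it suffices to treat one point of $\{z_1=z_2\}$.
We choose a point where $z_1=z_2<z_3<\dots<z_n$ are real.

By Proposition~\ref{prop:asym}, $\omega$ extends there as a nonvanishing holomorphic section of $\cV_0$.
Since $2\mu<1$, the densities $|\omega|^2$ are uniformly integrable as $z_1\to z_2$.
So on the divisor, $\norm\omega^2$ is the same integral for the $n-1$ weights $(2\mu,\mu,\dots,\mu)$.
By the first part of Proposition~\ref{prop:ks}, the form $g=-\partial\ov\partial\log\norm\omega^2$ is positive definite along the divisor.

Now integrate $\omega$ over the product of three Pochhammer loops about $[z_1,z_2]$, $[z_3,z_4]$ and $[z_5,z_6]$.
This compact cycle defines a flat linear functional on $V$.
The period is $(z_1-z_2)^{1-2\mu}=(z_1-z_2)^{2/p}$ times a holomorphic function.
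That function is nonzero at our point, because the integrand has constant phase on the product of the segments.
So the period is a local equation of the divisor in the chart.

If $\sigma_1(u)=0$, then $\nabla_u\omega$ is a multiple of $\omega$, so the derivative of this period along $u$ vanishes.
Hence $u$ is tangent to the divisor, and therefore $u=0$.

An isotropy group of $X_p$ acts effectively on a chart and leaves the immersion $x\mapsto\cV_0(x)$ invariant.
It is therefore trivial.
\end{proof}

\begin{proposition}[Completeness]\label{prop:complete}
The metric $g$ on $\cM_p$ is complete.
\end{proposition}

\begin{proof}
The monodromy about a cusp divisor $D_e$ is quasi-unipotent.
Let $N_e$ be the logarithm of a fixed unipotent power of it.
The real function
\[
\beta_e(x):=h(iN_ee_x,e_x)
\]
is well defined on $\cM_p$ near the whole of $D_e$.
We claim that $\beta_e\asymp1/\log(1/|q_e|)$.

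Work near a point of $D_e$, and let $D_1,\dots,D_r$ be the cusp divisors through it.
Pass to a local finite cover, with coordinates $s$ and $D_j=\{s_j=0\}$, on which the monodromy is unipotent and $\widehat\omega:=\prod_jq_j^{-m(s_j')}\omega$ is single-valued.
Here $s_j'$ is the size of the cluster attached to $D_j$.
Rescale the $N_j$ to be the monodromy logarithms on this cover, and put $y_j:=-\frac1{2\pi}\log|s_j|$.

By Proposition~\ref{prop:asym} we have $\norm{\widehat\omega}^2\asymp y_1\cdots y_r$.
So $\widehat\omega$ is a section of the Deligne extension \cite{CKS}, that is,
\[
\widehat\omega=\exp\Bigl(\sum_j\frac{\log s_j}{2\pi i}N_j\Bigr)a(s)\qquad\text{with $a$ holomorphic.}
\]
Then $\norm{\widehat\omega}^2=h\bigl(\exp(2i\sum y_jN_j)a,a\bigr)=:W(s;y)$ is a polynomial in $y$ with coefficients real-analytic in $s$.
In these terms $\beta_j=\partial_{y_j}W/(2W)$.

Let $s_j\to0$ with the other variables fixed.
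Since $W=O(y_j)$, the part of $W$ of degree at least $2$ in $y_j$ vanishes on $\{s_j=0\}$.
The remaining $y_l$ are algebraically independent over real-analytic germs, so each coefficient in that part vanishes on $\{s_j=0\}$.
It follows that, at our point, every monomial of $W$ other than $y_1\cdots y_r$ contributes $o(y_1\cdots y_r)$.
By the lower bound on $W$, the coefficient of $y_1\cdots y_r$ is positive there.
Hence $y_j\partial_{y_j}W/W\to1$, which proves the claim.

Next, differentiating along a tangent vector $u$ gives
\[
d\beta_e(u)=2\operatorname{Re}h\bigl(iN_ee_x,\sigma_1(u)e_x\bigr).
\]
By the norm estimates of \cite{CKS}, the Hodge norm of $N_e$ is $O(1/\log(1/|q_e|))$.
So $|d\log\beta_e(u)|\le C|u|$ near the compact divisor $D_e$.
For a large constant $c$, the function $\max(-\log\beta_e,c)$ therefore extends by $c$ to a Lipschitz function on $\cM_p$ that tends to infinity at $D_e$.
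The sum of these functions over all cusp divisors is proper and Lipschitz, so $g$ is complete.
\end{proof}

Thus the VHS on $X_p$ satisfies assumption U and has weight $3$.
By construction the lines $\cV_0(x)$ span $V$.
Theorems~\ref{thm:A} and \ref{thm:B} apply to it.

\subsection{Power quotients and Teichm\"uller space}\label{ssec:appl}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
By Theorem~\ref{thm:A}, $X_p$ is contractible and $\Gamma_p\to\PU(V,h)$ is injective with discrete image.

Let $\mathcal H$ be the hyperelliptic mapping class group of genus $n/2-1$.
For $n=6$ it is the full mapping class group of genus two.
By Birman--Hilden \cite{BH}, $\mathcal H$ surjects onto $\Mod_{0,n}$ with kernel generated by the hyperelliptic involution, and its nonseparating Dehn twists map onto the half twists.
So the quotient of $\mathcal H$ by their $p$-th powers maps onto $\Gamma_p$, with kernel generated by that involution.

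This quotient also acts on the first homology of the surface with coefficients in $\bZ/p$, where the involution acts by $-1\ne1$.
Hence it embeds in the product of $\Gamma_p$ with a finite group, and is linear.
Finitely generated linear groups are residually finite, by Malcev's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
We first show that $g$ is bi-Lipschitz to the Teichm\"uller metric, which equals the Kobayashi metric \cite{Roy71}.
The Ahlfors--Schwarz lemma bounds $g_H$, and hence $g$, by a multiple of the Kobayashi metric.

Conversely, $g$ is complete with Ricci curvature bounded below.
By the Schwarz lemma quoted in \S\ref{sssec:bounded}, it dominates a positive multiple of the Carath\'eodory metric.
The Bers embedding centered at any point has image between two concentric balls whose radii are in ratio $3$.
So the Carath\'eodory norm is at least one third of the Kobayashi norm.

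Part (1) now follows from Theorem~\ref{thm:A}.
For (2), the logarithm of the spectral radius is $\lim\delta(x,\varphi^kx)/k$, and the Teichm\"uller translation length of $\varphi$ is $\log\lambda(\varphi)$.
They are comparable by \eqref{eq:qi}.

For (3), the cotangent space of $\cM_{0,6}$ has the basis of quadratic differentials
\[
Q_j=\frac{t^j\,dt^2}{\prod_i(t-z_i)},\qquad j=0,1,2.
\]
Since $\mu=2\gamma=\frac12$, we have $\omega^2=\pm\det(Q_j(t_a))$.
So the rule $\norm{Q_0\wedge Q_1\wedge Q_2}:=\int|\omega|^2$ defines a hermitian metric on the canonical bundle, with Chern form $2c_1(\cV_0)$.

When a cluster of $s=2$, $3$ or $4$ points shrinks to the origin at scale $q$, the logarithmic cotangent bundle has the frame
\[
(Q_0,Q_1,Q_2),\qquad(qQ_0,Q_1,Q_2),\qquad\text{or}\qquad(q^2Q_0,qQ_1,Q_2)
\]
respectively.
Thus $Q_0\wedge Q_1\wedge Q_2$ has order $0$, $-1$ or $-3$ along the corresponding divisor, which is $2m(s)$ in each case.
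By Proposition~\ref{prop:asym}, the norm of a local frame of $K_{\ov\cM_{0,6}}(\log\partial)$ is then comparable to $\prod_e\log(1/|q_e|)$.
Such singularities contribute nothing to the degree, so
\[
2\int_Cf^*c_1(\cV_0)=\deg_{\ov C}f^*K_{\ov\cM_{0,6}}(\log\partial).
\]
Theorem~\ref{thm:B} completes the proof.
\end{proof}

\end{document}
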